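\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title[Varieties with a globally $F$-regular reduction]
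{On the rational connectedness of varieties with a globally $F$-regular reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective variety in characteristic zero. We show that $X$ is
rationally connected as soon as one of its reductions to positive
characteristic is globally $F$-regular. No hypothesis is made on the dimension,
the prime, or the canonical divisor. In particular, all projective varieties of
globally $F$-regular type are rationally connected. For these we also show that
the smooth locus has finite fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal complex projective variety. By a theorem of Schwede and
Smith \cite{SS}, if $X$ is of Fano type then it is of globally $F$-regular type,
that is, almost all of its reductions modulo $p$ are globally $F$-regular. They
asked whether the converse holds (\cite{SS}, Question 7.1). This is known for
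surfaces \cite{GT} and for Mori dream spaces \cite{GOST}. A variety of Fano type
is rationally connected (\cite{Zh}, \cite{HM}) and its smooth locus has finite
fundamental group \cite{Br}, so both properties are expected of varieties of
globally $F$-regular type. Their rational connectedness was studied in low
dimensions by Gongyo, Li, Patakfalvi, Schwede, Tanaka and Zong \cite{GLPSTZ}. We
prove both properties in every dimension, assuming only that a dense set of
reductions is globally $F$-regular (Corollary \ref{cor:pi1} and Theorem
\ref{th:main}). We do not answer the question of Schwede and Smith itself.

For rational connectedness we prove more: \emph{a single globally $F$-regular
reduction suffices}. This is a global counterpart of the theorem of Ma and
Schwede \cite{MS} that one $F$-rational reduction forces rational singularities.
Under this hypothesis $X$ need not be of Fano type (Remark \ref{rem:nine}). The
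closest earlier result is the theorem of Jovinelly, Lehmann and Riedl
\cite{JLR2} that globally $F$-regular projective varieties are rationally chain
connected in characteristic $p$; see also \cite{OPTWX} for globally $+$-regular
schemes. That conclusion does not lift to characteristic zero by itself, as the
unirational reductions of the Fermat quartic surface show. Nor can one simply
deform curves, since the smooth locus of a globally $F$-regular variety may
contain no very free curve \cite{JLR2}.

The argument runs as follows. If $X$ is not rationally connected, its maximal
rationally connected fibration gives a subsheaf of the cotangent sheaf with
pseudo-effective determinant. A slope inequality from \cite{JLR2}, applied to
the reduction, forces this determinant to be a torsion class. The associated
cyclic cover $X'$ of $X$ then carries a nonzero differential form of positive
degree. The main step (Proposition \ref{pr:cover}) is that $X'$ again has a
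globally $F$-regular reduction, even when $p$ divides the degree of the cover
and the family is not $\mathbb Q$-Gorenstein. This rests on a depth computation
with big Cohen--Macaulay algebras (Lemma \ref{lem:depth}). Hodge symmetry then
rules out the form.

\section{Globally $F$-regular families}

\subsection{Background}

Varieties are integral and defined over algebraically closed fields. Results
stated in the literature over $\mathbb C$ are used over other algebraically
closed fields of characteristic zero by the Lefschetz principle.

Let $Y$ be a normal projective variety of dimension $n$ with an ample line
bundle $H$. We write $T_Y$ for the tangent sheaf and $\Omega^{[1]}_Y$ for its
dual. For a torsion-free coherent sheaf $\cG$, let $c_1(\cG)\in\Cl(Y)$ be the
class of the determinant of $\cG|_{Y^\reg}$. Set $\deg D=D\cdot H^{n-1}$ for
$D\in\Cl(Y)$, and $\deg\cG=\deg c_1(\cG)$. A Weil divisor is \textbf{torsion} if
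its class in $\Cl(Y)$ has finite order.

\begin{definition}
A normal variety $Y$ of characteristic $p>0$ is \textbf{globally $F$-regular} if
for every effective divisor $E$ there is $e>0$ such that
$\cO_Y\to F^e_*\cO_Y(E)$ splits. An $F$-finite Noetherian domain $S$ is
\textbf{strongly $F$-regular} if for every nonzero $c\in S$ there are $e>0$ and
an $S$-linear map $\varphi:F^e_*S\to S$ with $\varphi(c)=1$.
\end{definition}

We use the following standard facts (cf.\ \cite{Sm}, \cite{SS}).
\begin{enumerate}[(i)]
\item Strongly $F$-regular rings are normal, Cohen--Macaulay and $F$-rational.
The local rings of a globally $F$-regular variety, and their completions, are
strongly $F$-regular.
\item If $Y$ is projective and globally $F$-regular, then $Y$ is Frobenius split
and $H^i(Y,\cO_Y)=0$ for $i>0$.
\item Global $F$-regularity of a projective variety is unaffected by extension
of the algebraically closed ground field.
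\end{enumerate}

Recall that a $p$-closed foliation is a saturated subsheaf of $T_Y$ that is
closed under brackets and $p$-th powers. The next result is due to Jovinelly,
Lehmann and Riedl.

\begin{theorem}[\cite{JLR2}, \S3]\label{th:jlr}
Let $Y$ be a normal projective Frobenius split variety of characteristic $p$.
\begin{enumerate}[(i)]
\item Every quotient of $T_Y$ has pseudo-effective first Chern class. In
particular $\deg\cG\le0$ for every subsheaf $\cG\subseteq\Omega_Y^{[1]}$.
\item If $\cF\subseteq T_Y$ is a $p$-closed foliation, then $(p-1)c_1(T_Y/\cF)$
is the class of an effective divisor.
\end{enumerate}
\end{theorem}

Part (i) is Theorem 3.6 of that paper. Part (ii) is contained in its proof, and
we recall the reason. Factor the relative Frobenius as $Y\to Z\to Y^{(1)}$ with
$Z=Y/\cF$. A splitting restricts to a nonzero $\cO_{Y^{(1)}}$-linear map
$\cO_Z\to\cO_{Y^{(1)}}$, so $K_{Z/Y^{(1)}}$ is effective by duality. By
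\cite{Ek}, Corollary 3.4, $K_Z$ pulls back to $K_Y-(p-1)c_1(\cF)$. Since
$K_{Y^{(1)}}$ pulls back to $pK_Y$, the class $K_{Z/Y^{(1)}}$ pulls back to
$(p-1)c_1(T_Y/\cF)$.

\begin{definition}\label{def:family}
Let $V$ be a complete discrete valuation ring with uniformizer $t$, fraction
field $K$ of characteristic zero, and algebraically closed residue field $k$ of
characteristic $p>0$. An \textbf{$F$-regular family} is a flat projective
$V$-scheme $\cX$ whose special fibre $X_0$ is a globally $F$-regular variety. We
write $X=\cX_{\overline K}$ for the geometric generic fibre. Degrees on $X$ and
$X_0$ are taken with respect to a fixed ample line bundle on $\cX$.
\end{definition}

An $F$-regular family remains one after a finite extension of $K$. Since
$X_0=\divi(t)$ is normal and Cohen--Macaulay, so is $\cX$. Moreover $X$ is a
normal variety, because geometric normality of fibres is an open condition and
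$h^0(X,\cO_X)\le h^0(X_0,\cO_{X_0})=1$. The scheme $\cX$ is smooth over $V$
along $X_0^\reg$, so restriction to $X_0^\reg$ defines a homomorphism
\[
\Cl(\cX)\longrightarrow\Cl(X_0),\qquad \cD\longmapsto D_0 .
\]
We have $\deg D_0=\deg\cD|_X$. Indeed, $X_0$ is a principal divisor, and every
other prime divisor of $\cX$ is flat over $V$.

\begin{remark}\label{rem:nine}
The variety $X$ need not be of Fano type. Starting from $\mathbb P^2_V$, blow up
nine sections in succession, each passing through a torus-fixed point of the
current special fibre. Then $X_0$ is toric, hence globally $F$-regular. The
sections through a given point are Zariski dense in the generic fibre, so we can
arrange that $X$ is the blow-up of nine distinct points on a smooth cubic. Then
$-K_X$ is nef with square zero, so it is not big.
\end{remark}

\begin{proposition}\label{pr:noforms}
Let $\cX$ be an $F$-regular family and let $W\to X$ be a projective resolution.
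Then $H^q(W,\cO_W)=0$ and $H^0(X^\reg,\Omega^q)=0$ for all $q>0$.
\end{proposition}

\begin{proof}
Ma and Schwede (\cite{MS}, \S3) show that an excellent local ring is
pseudo-rational if its quotient by a nonzerodivisor is $F$-rational. Applied to
the local rings of $\cX$ along $X_0$, this shows that $X$ has rational
singularities. Hence $H^q(W,\cO_W)=H^q(X,\cO_X)$, which vanishes for $q>0$ by
semicontinuity. By Hodge symmetry $H^0(W,\Omega_W^q)=0$. Finally, on a variety
with rational singularities every regular form on the smooth locus extends to a
resolution, by Kebekus and Schnell (\cite{KS}, Corollary 1.8).
\end{proof}

\subsection{Three lemmas on torsion divisors}

Our aim is to show that $F$-regular families are closed under cyclic covers. The
first lemma is a standard argument from Hochster's theory of solid algebras
\cite{Ho}.

\begin{lemma}\label{lem:solid}
Let $(S,\fm)$ be a complete local strongly $F$-regular ring of dimension $d$,
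and let $C$ be an $S$-algebra with $H^d_\fm(C)\ne0$. Then there is an $S$-linear
map $\sigma:C\to S$ with $\sigma(1)=1$.
\end{lemma}

\begin{proof}
The Matlis dual of $H^d_\fm(C)=C\otimes_SH^d_\fm(S)$ is $\Hom_S(C,\omega_S)$,
and $\omega_S$ embeds in $S$. So there is a nonzero $S$-linear map
$\theta:C\to S$. After premultiplying by an element of $C$ we have
$\theta(1)\neq0$. Choose $\varphi:F^e_*S\to S$ with $\varphi(\theta(1))=1$, and
set $\sigma(z)=\varphi(\theta(z^{p^e}))$.
\end{proof}

Statements like the next one are known when the total space has $F$-regular
singularities; see \cite{PS}. Here we have a hypothesis only on the special
fibre. As in \cite{MS}, we compare the two by means of a big Cohen--Macaulay
algebra. We use Andr\'e's theorem (\cite{An}, Th\'eor\`eme 0.7.1): every
complete Noetherian local ring $(R,\fm)$ has an algebra $B$ with $\fm B\ne B$ on
which every system of parameters is a regular sequence.

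\begin{lemma}\label{lem:depth}
Let $\cX$ be an $F$-regular family and let $\cD$ be a torsion Weil divisor on
$\cX$. Then $\cO_\cX(\cD)|_{X_0}$ is reflexive, and so is isomorphic to
$\cO_{X_0}(D_0)$.
\end{lemma}

\begin{proof}
Apply $\mathcal Hom(\cO_\cX(-\cD),-)$ to
$0\to\cO_\cX\xrightarrow{t}\cO_\cX\to\cO_{X_0}\to0$. This gives an injection
\[
\cO_\cX(\cD)|_{X_0}\hookrightarrow\mathcal Hom\big(\cO_\cX(-\cD),\cO_{X_0}\big)
\]
whose target is a reflexive sheaf on $X_0$. The cokernel is supported on the
singular locus of $X_0$. Suppose that it is nonzero, and let $(R,\fm)$ be the
completed local ring of $\cX$ at a generic point of its support. Then $R$ is a
normal domain, and $S=R/tR$ is strongly $F$-regular of dimension $d\ge2$. Let
$D$ be the divisor induced on $\Spec R$, and put $M=R(D)$, $M^\vee=R(-D)$ and
$M_0=\Hom_R(M^\vee,S)$. We have an exact sequence
\[
0\to M/tM\to M_0\to Q\to0
\]
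with $Q$ nonzero of finite length. Since $M_0$ has depth at least $2$, it yields
\begin{equation}\label{eq:lc}
H^1_\fm(M/tM)\cong Q,\qquad H^2_\fm(M/tM)\cong H^2_\fm(M_0).
\end{equation}

We claim that $M\to M_0$ induces the zero map on $H^2_\fm$. Write $mD=\divi(g)$
with $m>0$, choose an $m$-th root $\gamma$ of $g$ in an algebraic closure of
$\Frac R$, and let $R'$ be the normalization of $R$ in $(\Frac R)(\gamma)$. This
is a complete local domain, finite over $R$. For $a\in M$ and $b\in M^\vee$ the
$m$-th powers of $a\gamma$ and $b/\gamma$ lie in $R$, so $a\gamma$ and
$b/\gamma$ lie in $R'$. Let $B$ be an $R'$-algebra as in Andr\'e's theorem. As
$\dim R=d+1\ge3$, we have $H^2_\fm(B)=0$. A system of parameters of $S$ is a
regular sequence on $B/tB$, so $H^d_\fm(B/tB)\ne0$. By Lemma \ref{lem:solid}
there is an $R$-linear map $\sigma:B\to S$ with $\sigma(1)=1$. Consider the
$R$-linear maps
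\[
M\to B,\quad a\mapsto a\gamma,\qquad\qquad
B\to M_0,\quad z\mapsto\big(b\mapsto\sigma(z\cdot(b/\gamma))\big).
\]
Their composite sends $a$ to the map $b\mapsto ab\bmod t$, so it is the natural
map $M\to M_0$. Thus the latter factors through $B$, and the claim follows.

By the claim and \eqref{eq:lc}, the last arrow in the exact sequence
\[
0=H^1_\fm(M)\to H^1_\fm(M/tM)\to H^2_\fm(M)\xrightarrow{\ t\ }H^2_\fm(M)\to
H^2_\fm(M/tM)
\]
is zero. Since $M$ is reflexive and $\dim R\geq3$, we have
$\operatorname{depth}M_P+\dim R/P\ge3$ for all primes $P\neq\fm$. Hence
$H^2_\fm(M)$ is finitely generated, by Grothendieck's finiteness theorem.
Nakayama's lemma gives $H^2_\fm(M)=0$. Therefore $Q=0$, a contradiction.
\end{proof}

Let $D$ be a Weil divisor of order exactly $m$ in the class group of a normal
scheme $Y$. An isomorphism $\cO_Y(mD)\cong\cO_Y$ makes
\[
\cA=\bigoplus_{i=0}^{m-1}\cO_Y(iD)
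\]
a $\mathbb Z/m$-graded algebra. We call $\Spec_Y\cA$ a \textbf{cyclic cover}
attached to $D$. The third lemma is the projective form of a theorem of
Carvajal-Rojas \cite{CR}, and the proof is an adaptation of his. Note that $p$
may divide $m$.

\begin{lemma}\label{lem:cyclic}
Let $Y$ be a globally $F$-regular projective variety over $k$, and let $D$ have
order exactly $m$ in $\Cl(Y)$. Then any cyclic cover $Y'$ attached to $D$ is a
globally $F$-regular variety.
\end{lemma}

\begin{proof}
Let $\tau:\cA\to\cO_Y$ be the projection to degree $0$. The pairing
$(a,b)\mapsto\tau(ab)$ identifies $\cA$ with $\mathcal Hom(\cA,\cO_Y)$: this is
clear on $Y^\reg$, and both sheaves are reflexive. Also $H^0(Y,\cA)=k$, since an
effective divisor in the class of $iD$ has degree zero and so is zero.

Let $H$ be ample on $Y$ and let $0\neq c\in H^0(Y,\cA\otimes H^j)$. For $l\gg0$
the sheaf $\cA\otimes H^l$ is globally generated, so it has a section $b$ with
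$\tau(bc)\ne0$. Choose $e>0$ and $\varphi:F^e_*H^{j+l}\to\cO_Y$ with
$\varphi(\tau(bc))=1$. Using the pairing, define
$\psi:F^e_*(\cA\otimes H^j)\to\cA$ by
\[
\tau\big(a\,\psi(z)\big)=\varphi\big(\tau(a^{p^e}bz)\big)
\quad\text{for all local sections $a$ of $\cA$.}
\]
The map $\psi$ is $\cA$-linear. The section $\psi(c)$ lies in $H^0(Y,\cA)=k$ and
satisfies $\tau(\psi(c))=1$, so $\psi(c)=1$. Thus, with $H'$ the ample pullback
of $H$ to $Y'$, for every nonzero section $c$ of $H'^{\,j}$ the map
\[
\cO_{Y'}\to F^e_*H'^{\,j},\qquad a\mapsto a^{p^e}c,
\]
is split injective for some $e>0$.

Taking $c=1$ shows that $Y'$ is reduced. Injectivity also shows that no nonzero
$c$ vanishes on an irreducible component, so $Y'$ is irreducible. The
coordinate rings of the affine open sets $\{h\ne0\}$, with $h$ a section of a
positive power of $H'$, are now strongly $F$-regular. So $Y'$ is normal. Every
effective divisor on $Y'$ is dominated by some $\divi(c)$, and the lemma
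follows.
\end{proof}

\subsection{Subsheaves of the cotangent sheaf}

\begin{proposition}\label{pr:cover}
Let $\cX$ be an $F$-regular family and let $\cD$ be a torsion Weil divisor on
$\cX$. Then $\cD$ and $D_0$ have the same order, and any cyclic cover $\cX'$
attached to $\cD$ is an $F$-regular family.
\end{proposition}

\begin{proof}
Suppose that $iD_0\sim0$, and set $\cL=\cO_\cX(i\cD)$. By Lemma \ref{lem:depth}
we have $\cL|_{X_0}\cong\cO_{X_0}$. By Nakayama's lemma $\cL$ is invertible
along $X_0$, and hence everywhere. Since $H^1(X_0,\cO_{X_0})=0$, multiplication
by $t$ is surjective on the finite $V$-module $H^1(\cX,\cL)$, which therefore
vanishes. So the trivializing section of $\cL|_{X_0}$ lifts to $\cX$. The lift
vanishes nowhere, by properness. Thus $i\cD\sim0$, and the orders agree.

The scheme $\cX'$ is flat and projective over $V$. By Lemma \ref{lem:depth},
applied to all multiples of $\cD$, its special fibre is the spectrum of the
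reflexive algebra $\bigoplus_{i=0}^{m-1}\cO_{X_0}(iD_0)$, where $m$ is the
common order. This is a cyclic cover attached to $D_0$, as the multiplication is
determined over $X_0^\reg$. Now apply Lemma \ref{lem:cyclic}.
\end{proof}

\begin{theorem}\label{th:subsheaf}
Let $\cX$ be an $F$-regular family and let $\cG\subseteq\Omega_X^{[1]}$ be a
nonzero coherent subsheaf. Then $\deg\cG\le0$, and $c_1(\cG)$ is not torsion.
\end{theorem}

\begin{proof}
Let $q$ be the rank of $\cG$. After a finite extension of $K$ we may assume that
$\cG$ is defined over $K$.

For the inequality we may assume that $\cG$ is saturated. Let $\cU\subseteq\cX$
be the locus where $\cX$ is smooth over $V$. The generic fibre of $\cG$
determines a saturated subsheaf $\widetilde\cG\subseteq\Omega^1_{\cU/V}$. Write
$\det\widetilde\cG=\cO_\cU(\cD)$ with $\cD\in\Cl(\cX)$. A saturated subsheaf is
a subbundle in codimension one, and in particular at the generic point of $X_0$.
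Its fibre there determines a saturated subsheaf
$\cG_0\subseteq\Omega^{[1]}_{X_0}$ of rank $q$. The map
$\cO_\cU(\cD)\to\Omega^q_{\cU/V}$ restricts to an injection
$\cO(D_0)\to\Omega^q$ on $X_0^\reg$, and the saturation of the image is
$\det\cG_0$. By Theorem \ref{th:jlr}(i),
\[
\deg\cG=\deg D_0\le\deg\cG_0\le0 .
\]

Now let $\cG$ be arbitrary again, and suppose that $D=c_1(\cG)$ is torsion.
After a further finite extension, $D$ is represented by a torsion divisor on
$\cX_K$. Its closure in $\cX$ is torsion too, because $X_0$ is a principal prime
divisor. Let $\cX'$ be a cyclic cover attached to this closure, and let
$\nu:X'\to X$ be the map of geometric generic fibres. Over $X^\reg$ the map
$\nu$ is \'etale and trivializes $\cO(D)$. Hence the inclusion
$\cO(D)\hookrightarrow\Omega^q_{X^\reg}$ gives a nonzero $q$-form on
$\nu^{-1}(X^\reg)$. The complement of this open set has codimension at least two
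in $X'$, so the form extends to the smooth locus of $X'$. But $\cX'$ is an
$F$-regular family by Proposition \ref{pr:cover}. This contradicts Proposition
\ref{pr:noforms}.
\end{proof}

\section{Rational connectedness and the smooth locus}

Let $X$ be a projective variety over an algebraically closed field $\Bbbk$ of
characteristic zero. A \textbf{model} of $X$ is a flat projective scheme $X_A$
over a Noetherian subring $A\subseteq\Bbbk$ with $X_A\otimes_A\Bbbk\cong X$. For
$\mu\in\Spec A$, a subscript $\mu$ denotes the geometric fibre over $\mu$.

\begin{definition}
We say that $X$ \textbf{has a globally $F$-regular reduction} if, for some model
and some point $\mu$ of positive residue characteristic, $X_\mu$ is a globally
$F$-regular variety. We say that $X$ is of \textbf{dense globally $F$-regular
type} if, for some model with $A$ finitely generated over $\mathbb Z$, this
holds for a Zariski dense set of closed points $\mu$.
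\end{definition}

Varieties of globally $F$-regular type are of dense globally $F$-regular type.
The density condition persists when $A$ is replaced by a larger finitely
generated subring of $\Bbbk$.

A globally $F$-regular reduction $X_\mu$ gives rise to an $F$-regular family.
Choose a discrete valuation ring of $\Frac A$ dominating the local ring at
$\mu$, extend it to a complete discrete valuation ring $V$ with algebraically
closed residue field, and take $\cX=X_A\otimes_AV$. Both $X$ and
$\cX_{\overline K}$ come from the same variety over $\overline{\Frac A}$ by
extension of the ground field. So Proposition \ref{pr:noforms} and Theorem
\ref{th:subsheaf} apply to $X$, provided that the polarization and the subsheaf
in question are defined on the model. In the dense case this can be arranged for
any given polarization and subsheaf.

The following lemma produces torsion classes.

\begin{lemma}\label{lem:torsion}
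Let $X$ be a normal projective variety of characteristic zero with an ample line
bundle $H$, and let $\pi:W\to X$ be a projective resolution with
$H^1(W,\cO_W)=0$. Let $M$ be a divisor on $W$ satisfying one of the following:
\begin{enumerate}[(i)]
\item $M$ is numerically equivalent to a real linear combination of
$\pi$-exceptional divisors;
\item $M$ is pseudo-effective and $\deg\pi_*M\le0$.
\end{enumerate}
Then $\pi_*M$ is torsion.
\end{lemma}

\begin{proof}
In case (i) the coefficients can be taken rational, since they solve a linear
system defined over $\mathbb Q$. As $H^1(W,\cO_W)=0$, numerically trivial line
bundles on $W$ are torsion. So a positive multiple of $M$ is linearly equivalent
to an exceptional divisor, and we push forward.

In case (ii) take the divisorial Zariski decomposition $M=P+N$ (\cite{Na},
Chapter III). Here $N\ge0$ and the class of $P$ lies in the closed movable cone.
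Thus, with $n=\dim X$, we have $P\cdot E\cdot L_1\cdots L_{n-2}\ge0$ whenever
$E$ is effective and the $L_i$ are nef. Put $h=\pi^*H$ and write
$h\sim_{\mathbb Q}L+E$ with $L$ ample and $E\geq0$. Then
\[
P\cdot h^{n-1}\ \ge\ P\cdot L\cdot h^{n-2}\ \ge\ \cdots\ \ge\ P\cdot L^{n-1}\ \ge\ 0 .
\]
Also $N\cdot h^{n-1}\ge0$, while $(P+N)\cdot h^{n-1}=\deg\pi_*M\le0$. Hence
$N\cdot h^{n-1}=0$, so $N$ is exceptional, and $P\cdot L^{n-1}=0$, so the
pseudo-effective class $P$ is zero. We are now in case (i).
\end{proof}

We first treat varieties with many globally $F$-regular reductions.

\begin{theorem}\label{th:ample}
Let $X$ be a normal projective variety of dense globally $F$-regular type and of
positive dimension, and let $H$ be ample. Then every nonzero torsion-free
quotient of $T_X$ has positive degree. Consequently $T_X|_C$ is ample for a
general complete intersection curve $C\subseteq X^\reg$ of sufficiently high
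degree.
\end{theorem}

\begin{proof}
If $n=\dim X$ is $1$, then $X=\mathbb P^1$ by Proposition \ref{pr:noforms}. So
let $n\ge2$. By Flenner's restriction theorem \cite{Fl}, the Harder--Narasimhan
filtration of $T_X$ restricts to that of $T_X|_C$. In characteristic zero, a
vector bundle on a curve is ample if its Harder--Narasimhan slopes are positive
\cite{Ha}. It is therefore enough to show that the last Harder--Narasimhan
quotient $T_X/\cF$ has positive degree.

Suppose not, and let $D=c_1(T_X/\cF)$. The dual of $T_X/\cF$ is a subsheaf of
$\Omega^{[1]}_X$. By Theorem \ref{th:subsheaf}, $\deg D=0$ and $D$ is not
torsion. Then $(T_X/\cF)|_C$ is semistable of degree zero, while $\cF|_C$ and
$\bigwedge^2\cF|_C$ are ample or zero. Choose a projective resolution
$\pi:W\to X$, with exceptional prime divisors $E_1,\dots,E_r$, and a divisor $M$
on $W$ with $\pi_*M=D$.

Spread out all these objects over a finitely generated ring $A$. After shrinking
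$\Spec A$, the following hold for every $\mu$. The map $\pi_\mu$ is a resolution
whose exceptional prime divisors are the $E_{i,\mu}$. On a smooth open subset of
$X_\mu$ that contains $C_\mu$ and has complement of codimension at least two,
$\cF_\mu$ is a subbundle of the tangent bundle, with quotient of determinant
$D_\mu$. Finally, ampleness and semistability of bundles on curves are open
conditions. So the properties just listed for $C$ hold for $C_\mu$, and hence
for a general complete intersection curve of the same type in $X_\mu$.

Choose a closed point $\mu$ with $X_\mu$ globally $F$-regular, of characteristic
$p$. On a curve, there is no nonzero map from an ample bundle to a semistable
bundle of degree zero. Hence the bracket
$\bigwedge^2\cF_\mu\to T_{X_\mu}/\cF_\mu$ vanishes along general complete
intersection curves, and so vanishes. The $p$-th power then defines a linear map
$F^*\cF_\mu\to T_{X_\mu}/\cF_\mu$, which vanishes for the same reason. Thus
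$\cF_\mu$ defines a $p$-closed foliation. By Theorem \ref{th:jlr}(ii) the class
$(p-1)D_\mu$ is effective. Its degree is zero, so it is trivial.

Hence there are integers $a_i$ such that $G=(p-1)M-\sum a_iE_i$ has linearly
trivial reduction on $W_\mu$. Let $L$ be a relatively ample line bundle on the
model of $W$. Intersection numbers are constant in the family, so
$G\cdot L^{n-1}=G^2\cdot L^{n-2}=0$ on $W$. By the Hodge index theorem $G$ is
numerically trivial. Lemma \ref{lem:torsion}(i) and Proposition
\ref{pr:noforms} now show that $D$ is torsion, a contradiction.
\end{proof}

The passage from here to the fundamental group uses known ideas. Curves are made
to move by composing with Frobenius, as in Mori's work, and very free curves of
higher genus are used to bound fundamental groups in \cite{JLR1}. For \'etale
fundamental groups, finiteness results by reduction modulo $p$ were obtained in
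\cite{BGO}.

\begin{corollary}\label{cor:pi1}
If $X$ is a normal complex projective variety of dense globally $F$-regular
type, then the topological fundamental group of $X^\reg$ is finite.
\end{corollary}

\begin{proof}
We may assume $\dim X>0$. Put $U=X^\reg$, let $\iota:C\hookrightarrow U$ be a
smooth curve as in Theorem \ref{th:ample}, of genus $g$, and fix distinct points
$x,y\in C$. Spread out over a finitely generated ring $A$, so that $U_A$ and
$C_A$ are smooth, $x$ and $y$ are disjoint sections, and $T=\iota^*T_{U_A/A}$ is
ample on each fibre of $C_A$. Take a closed point $\mu$, and let $\Phi$ be the
Frobenius endomorphism of $C_\mu$ relative to the finite residue field.

Since $T_\mu$ is ample, there is $\varepsilon>0$ such that every line bundle
quotient of $\Phi^{e*}T_\mu$ has degree at least $\varepsilon\deg\Phi^e$. For
$e\gg0$ this exceeds $2g$, so there is no nonzero map
$\Phi^{e*}T_\mu\to\omega_{C_\mu}(x+y)$. By Serre duality,
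\[
H^1\big(C_\mu,(\Phi^{e*}T_\mu)(-x-y)\big)=0 .
\]
This group contains the obstructions to deforming $\iota\circ\Phi^e$ with
prescribed values at $x$ and $y$ (cf.\ \cite{Ko96}, II.1.7). So the evaluation
map
\[
(\ev_x,\ev_y):\Hom_A(C_A,U_A)\longrightarrow U_A\times_AU_A
\]
is smooth at $[\iota\circ\Phi^e]$. Its smooth locus is thus nonempty and flat
over $A$, and so has a point over $\mathbb C$.

Over $\mathbb C$, let $\mathcal M$ be a connected component of a nonempty fibre
of $\ev_x$ on this smooth locus. Then $\mathcal M$ is a smooth variety and
$\ev_y:\mathcal M\to U$ is smooth, hence dominant. For a dominant morphism of
normal complex varieties, the image of the fundamental group has finite index
(\cite{Ko95}, 2.10). On the other hand, a path from $y$ to $x$ in $C$ gives a
homotopy from $\ev_y$ to the constant map $\ev_x$ on $\mathcal M$. So the
trivial subgroup has finite index in $\pi_1(U)$.
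\end{proof}

We end with the theorem on rational connectedness, for which one reduction is
enough.

\begin{theorem}\label{th:main}
Let $X$ be a projective variety of characteristic zero that has a globally
$F$-regular reduction. Then $X$, and every resolution of $X$, is rationally
connected. In particular, this holds for every projective variety of globally
$F$-regular type, or of dense globally $F$-regular type.
\end{theorem}

\begin{proof}
Rational connectedness is unaffected by extension of the algebraically closed
ground field, and it is a birational invariant of smooth proper varieties. So we
may assume that $X$ is the geometric generic fibre of an $F$-regular family, and
it suffices to treat one resolution. Choose a projective resolution
$\pi:W\to X$ on which the maximal rationally connected fibration is a morphism
$f:W\to Z$ onto a smooth projective variety. We must show that $Z$ is a point.

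Suppose that $\dim Z>0$. By Graber, Harris and Starr (\cite{GHS}, Corollary
1.4), $Z$ is not uniruled. By Boucksom, Demailly, P\u aun and Peternell
(\cite{BDPP}, Corollary 0.3), $K_Z$ is then pseudo-effective, and hence so is
$M=f^*K_Z$. The map $\pi$ is an isomorphism over an open set whose complement in
$X$ has codimension at least two. Restricting the injection
$f^*\Omega^1_Z\to\Omega^1_W$ to this open set and extending, we obtain a nonzero
coherent subsheaf $\cG\subseteq\Omega^{[1]}_X$ with $c_1(\cG)=\pi_*M$.

By the first assertion of Theorem \ref{th:subsheaf} we have $\deg\pi_*M\le0$,
and by Proposition \ref{pr:noforms} we have $H^1(W,\cO_W)=0$. Lemma
\ref{lem:torsion}(ii) shows that $c_1(\cG)$ is torsion. This contradicts the
second assertion of Theorem \ref{th:subsheaf}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e, \emph{La conjecture du facteur direct}, Publ. Math.
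IH\'ES \textbf{127} (2018).

\bibitem{BGO} B. Bhatt, O. Gabber and M. Olsson, \emph{Finiteness of \'etale
fundamental groups by reduction modulo $p$}, preprint, 2017.

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell,
\emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of
negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem{Br} L. Braun, \emph{The local fundamental group of a Kawamata log
terminal singularity is finite}, Invent. Math. \textbf{226} (2021).

\bibitem{CR} J. Carvajal-Rojas, \emph{Finite torsors over strongly $F$-regular
singularities}, \'Epijournal G\'eom. Alg\'ebrique \textbf{6} (2022).

\bibitem{Ek} T. Ekedahl, \emph{Foliations and inseparable morphisms}, Algebraic
geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 2, 1987.

\bibitem{Fl} H. Flenner, \emph{Restrictions of semistable bundles on projective
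varieties}, Comment. Math. Helv. \textbf{59} (1984).

\bibitem{GLPSTZ} Y. Gongyo, Z. Li, Zs. Patakfalvi, K. Schwede, H. Tanaka and
R. Zong, \emph{On rational connectedness of globally $F$-regular threefolds},
Adv. Math. \textbf{280} (2015).

\bibitem{GOST} Y. Gongyo, S. Okawa, A. Sannai and S. Takagi,
\emph{Characterization of varieties of Fano type via singularities of Cox
rings}, J. Algebraic Geom. \textbf{24} (2015).

\bibitem{GT} Y. Gongyo and S. Takagi, \emph{Surfaces of globally $F$-regular and
$F$-split type}, Math. Ann. \textbf{364} (2016).

\bibitem{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally
connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{HM} C. Hacon and J. McKernan, \emph{On Shokurov's rational
connectedness conjecture}, Duke Math. J. \textbf{138} (2007).

\bibitem{Ha} R. Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math.
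J. \textbf{43} (1971).

\bibitem{Ho} M. Hochster, \emph{Solid closure}, Contemp. Math. \textbf{159}
(1994).

\bibitem{JLR1} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Free curves and
fundamental groups}, preprint, 2025.

\bibitem{JLR2} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Globally $F$-regular
varieties are rationally chain connected}, arXiv:2611.25068.

\bibitem{KS} S. Kebekus and C. Schnell, \emph{Extending holomorphic forms from
the regular locus of a complex space to a resolution of singularities}, J. Amer.
Math. Soc. \textbf{34} (2021).

\bibitem{Ko95} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms},
Princeton University Press, 1995.

\bibitem{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties},
Springer, 1996.

\bibitem{MS} L. Ma and K. Schwede, \emph{Singularities in mixed characteristic
via perfectoid big Cohen--Macaulay algebras}, Duke Math. J. \textbf{170} (2021).

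\bibitem{Na} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ
Memoirs \textbf{14}, 2004.

\bibitem{OPTWX} E. A. \"Ozavc\i, Zs. Patakfalvi, K. Tucker, J. Waldron and
Z. Xu, \emph{On rational chain connectedness of globally $+$-regular varieties},
arXiv:2602.16945.

\bibitem{PS} Zs. Patakfalvi and K. Schwede, \emph{Depth of $F$-singularities and
base change of relative canonical sheaves}, J. Inst. Math. Jussieu \textbf{13}
(2014).

\bibitem{SS} K. Schwede and K. E. Smith, \emph{Globally $F$-regular and log Fano
varieties}, Adv. Math. \textbf{224} (2010).

\bibitem{Sm} K. E. Smith, \emph{Globally $F$-regular varieties: applications to
vanishing theorems for quotients of Fano varieties}, Michigan Math. J.
\textbf{48} (2000).

\bibitem{Zh} Q. Zhang, \emph{Rational connectedness of log $\mathbb Q$-Fano
varieties}, J. Reine Angew. Math. \textbf{590} (2006).

\end{thebibliography}

\end{document}
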